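\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\EO}{\mathbb E_\Omega}
\newcommand{\C}{\mathbb C}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cB}{\mathcal B}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\Poi}{Poi}

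\title{The mobility edge of the critical Erd\H{o}s--R\'enyi graph\\ at the scale of single eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the adjacency matrix of the Erd\H{o}s--R\'enyi graph $\mathbb G(N,d/N)$ with $d=b\log N$. For $b<b_*=1/(\log 4-1)$ its spectrum contains a delocalized and a semilocalized phase. For $\frac23b_*<b<b_*$ we determine the spectrum at the point where they meet. The transition takes place between two consecutive eigenvalues, across which the $\ell^\infty$ norm of the eigenvector jumps by a power of $N$. The eigenvalues below the transition converge to the $\mathrm{Airy}_1$ process. Those above it converge, on a larger explicit scale, to the squared points of an independent Poisson process. Both are centred at the spectral radius of the universal cover of the graph with its hubs removed. This description fails for $b\le\frac23b_*$. The proof combines loop equations around the Green function of the universal cover with a local limit theorem for this Green function at polynomially small scales.
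\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Hamiltonian of a disordered quantum system may have delocalized eigenvectors in one part of its spectrum and localized eigenvectors in another. An energy separating the two phases is called a \emph{mobility edge}. One expects random matrix statistics on the first side and Poisson statistics on the second. Much less is understood about the mobility edge itself. How many eigenvalues does the transition take, and which point process do they form?

We study these questions for the Erd\H{o}s--R\'enyi graph $\mathbb G=\mathbb G(N,d/N)$. Let $\mathsf H$ be its adjacency matrix divided by $\sqrt d$, with eigenvalues $\lambda_1\ge\dots\ge\lambda_N$ and orthonormal eigenvectors $u_1,\dots,u_N$. We measure localization by
\[
q(u):=\max_x u(x)^2\in[N^{-1},1].
\]
For $d\ge(\log N)^{2+\kappa}$, Henheik and Knowles \cite{HK} recently proved optimal delocalization and GOE statistics inside $(-2,2)$, leaving open the neighbourhood of the energy $2$. In the sparser regime
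\[
d=b\log N,\qquad b<b_*:=\frac1{\log4-1},\qquad \gamma:=1-\frac b{b_*},
\]
this neighbourhood contains a phase transition, discovered by Alt, Ducatez and Knowles \cite{ADK2}. Eigenvectors below $2$ are completely delocalized. Above $2$ there are $N^{\gamma+o(1)}$ eigenvalues, whose eigenvectors concentrate around vertices of large degree. These results leave out a window of width $o(1)$ around $2$. For $\gamma<1/3$ we resolve this window down to individual eigenvalues.

\subsection*{Notations}
Quantities depend on $N$ unless they are called fixed or constant. We write $X\lesssim Y$ for $X=O(Y)$, and $X\asymp Y$ if $X\lesssim Y\lesssim X$. An event holds \emph{with high probability} if its probability is $1-o(1)$, and \emph{with very high probability} if it is $1-O(N^{-D})$ for every fixed $D$. For an array $f$ indexed by one or more vertices, $\av f$ is the average of its entries and $\|f\|:=\av{|f|^2}^{1/2}$. Unnormalized $\ell^p$ norms are written $|f|_p$, and the operator norm $\|\cdot\|_\op$. Vectors are multiplied entrywise, and $\one=(1,\dots,1)^*$.

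\subsection{Results}
Fix $\frac23b_*<b<b_*$, so that $0<\gamma<\frac13$. Let $k$ be the smallest index $i\ge2$ with $q(u_i)\le N^{-(\gamma+1/3)/2}$. The index $i=1$ belongs to the Perron--Frobenius eigenvalue and plays no role.

\begin{theorem}[Sharp mobility edge]\label{thm:vec}
For every fixed $\kappa>0$, with high probability,
\[
q(u_i)\ge N^{-\gamma-\kappa}\quad\text{for all }2\le i<k,\qquad
q(u_i)\le N^{-1/3+\kappa}\quad\text{for all }i\ge k\text{ with }\lambda_i\ge0.
\]
\end{theorem}

Our main result gives the joint law of the eigenvalues on the two sides of the index $k$. Fix a small $\epsilon>0$. A vertex is a \emph{hub} if its degree exceeds $(2-\epsilon)d$, and the \emph{core} is the graph obtained by deleting the hubs. Let $\varrho$ be the spectral radius of the universal cover of the core, and set
\begin{equation}\label{Lsigma}
L:=\frac{\varrho}{\sqrt d},\qquad
\sigma:=\frac{Nd}{\sqrt\pi}\sum_{l\ge0}\ee^{-d}\frac{d^l}{l!}\,\ee^{-(l-2d-4)^2/4}\asymp\sqrt d\,N^\gamma .
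\end{equation}
Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the $\mathrm{Airy}_1$ process, the limit of the largest GOE eigenvalues. Let $0<T_1<T_2<\cdots$ be an independent Poisson process of unit intensity.

\begin{theorem}[Spectral statistics at the mobility edge]\label{thm:val}
For every small enough fixed $\epsilon>0$, we have $d(L-2)\to1$ in probability, and
\[
\Bigl(N^{2/3}(\lambda_{k+j-1}-L),\ \sigma^2(\lambda_{k-j}-L)\Bigr)_{j\ge1}\longrightarrow\bigl(\mathfrak a_j,\ T_j^2\bigr)_{j\ge1}
\]
in the sense of finite-dimensional distributions.
\end{theorem}

Thus the last eigenvalue $\lambda_k$ of the delocalized phase has Tracy--Widom fluctuations around $L$, although $N^{\gamma+o(1)}$ eigenvalues lie above it. It is followed by a gap of order $\sigma^{-2}\gg N^{-2/3}$, and
$\P(\sigma^2(\lambda_{k-1}-\lambda_k)>t)\to\ee^{-\sqrt t}$.

\begin{remark}[Optimality of the threshold $\frac23b_*$]
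For $b\le\frac23b_*$ the convergence in Theorem \ref{thm:val} is false for every choice of $k$ and $L$. Indeed, then $\sigma^{-2}\ll N^{-2/3}$, and $\lambda_k\le\lambda_{k-1}$ would force $\mathfrak a_1\le0$ almost surely. We do not identify the statistics in that regime.
\end{remark}

\begin{remark}[The eigenvector bounds]
Theorem \ref{thm:vec} locates a discontinuity of the exponent of $q$. It does not assert complete localization just above the gap or complete delocalization just below it, and we expect neither. The exponent $1/3$ is not claimed to be optimal.
\end{remark}

\subsection{Background}
The threshold $b_*$ for outliers was found in \cite{ADK1,TY}, and the two phases were established in \cite{ADK2,ADK3}. For $b<b_*$ the largest nontrivial eigenvalues have Poisson statistics \cite{ADK4}; they lie at a distance of order one from the mobility edge. The closest earlier work is \cite{ADK5}. For $b$ near $b_*$, it proves localization down to $2+o(1)$ and computes the divergence of the localization length. Mobility edges have also been located for L\'evy matrices \cite{ABL}, for the Anderson model on trees and random regular graphs \cite{AL,LL}, and in a Rosenzweig--Porter-type model \cite{CEH}. To our knowledge, none of these works determines the point process at the transition.

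Airy statistics for Erd\H{o}s--R\'enyi graphs were obtained in \cite{EKYY,LS,HLY,HY}, with related rigidity results in \cite{HeK,Lee}. These papers require $d\ge N^\kappa$, where there is no localized phase. The random shift of the edge, first observed in \cite{HLY}, is described there by a finite expansion in $1/d$. For $d\asymp\log N$, no finite number of terms reaches the precision $N^{-2/3}$. For random regular graphs of fixed degree, which have neither hubs nor a random shift, universality is known at the edge \cite{HMY} and in the bulk \cite{OAI,HHW}.

\subsection{Overview of the proof}
Each hub $x$ acts on the core like a spike in the Baik--Ben Arous--P\'ech\'e transition \cite{BBP}. Its distance from criticality is a real number $V_x^*\approx2-\deg(x)/d$. It creates an eigenvalue near $L+(V_x^*/2)^2$ if $V_x^*$ is small and negative. The proof has three parts.

\begin{enumerate}
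\item \emph{The core has an Airy edge at $L$.} In \cite{HK} it is suggested that near the edge the Green function should be compared with a random approximation. We take the Green function of the universal cover, which solves Aomoto's equations \cite{Ao} and sums the expansion in $1/d$ to all orders. We then verify the edge loop equations of Bourgade and Huang \cite{BH}. As in \cite{HK}, the basic operation is the addition of one edge. Moments are bounded recursively, as in \cite{LS,HLY}.

\item \emph{The $V_x^*$ form a Poisson process near $0$.} This requires a local limit theorem at scale $N^{-\gamma}$ for a sum of only $O(\log N)$ discrete variables. The idea that the cavity recursion \cite{AAT} improves its own anticoncentration is from \cite{ADK5}. We implement it in Fourier space, which gives the exact density.

\item \emph{The hubs decouple.} We take the Schur complement onto the hubs. Its off-diagonal entries typically have size $N^{-1/3}$, so their effect is governed by $N^{-1/3}\sum_x|V_x^*|^{-1}\approx N^{\gamma-1/3}$.
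\end{enumerate}

Section \ref{sec:hubs} states the results of the first two parts and carries out the third. The first part occupies Sections \ref{sec:tree}--\ref{sec:edge}, and the second Section \ref{sec:llt}.

\section{Core and hubs: Proof of Theorems \ref{thm:vec} and \ref{thm:val}}\label{sec:hubs}

Throughout we write
\[
p:=d/N,\qquad h:=d^{-1/2},\qquad\theta:=N^{-1/3},\qquad\Delta:=\lfloor(2-\epsilon)d\rfloor,\qquad\tau:=4\epsilon,
\]
and we take $\epsilon$ so small that $\gamma+20\tau<1/3$. By \cite[Theorem 5.2]{LR}, for every $D$ there is $C$ such that
\begin{equation}\label{gapfull}
\P\bigl(\|\mathsf H-hp\one\one^*\|_\op>C\bigr)\le N^{-D}.
\end{equation}
In particular we may fix $R\ge3$ such that $\lambda_2\le R-1$ with high probability. Lemmas \ref{lem:dec}--\ref{lem:cover} are proved in Appendix \ref{app}.

\begin{lemma}[Decoupling]\label{lem:dec}
With high probability the number of hubs takes a value $n$ with the following properties.
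\begin{enumerate}
\item[(i)] $n=(1+o(1))N\,\P(\Poi(d)>\Delta)\le N^{\gamma+\tau}$.
\item[(ii)] Given this value, $\mathbb G$ has the following law, up to relabelling and an error $o(1)$ in total variation. The core is $\mathbb G(N-n,p)$ conditioned on having maximal degree at most $\Delta$. Independently, each hub $x$ is joined to $d_x$ independent uniform vertices $y_{x1},\dots,y_{xd_x}$ of the core, where the $d_x$ are independent $\Poi(d)$ variables conditioned on $\Delta<d_x\le3d$.
\item[(iii)] The core in (ii) satisfies the analogue of \eqref{gapfull}. With high probability its empirical degree distribution is within $N^{-1/4}$ of $\Poi(d)$ in total variation.
\end{enumerate}
\end{lemma}

From now on we fix such an $n$, work in the model (ii), and write $N$ and $d$ for $N-n$ and $(N-n)p$. This multiplies $\mathsf H$ and $L$ by a common factor $1+o(1)$, and the two scales by $1+o(1)$, so it does not affect the theorems. We use $\P,\E$ for the core, and $\mathbf P,\mathbf E$ for further randomness given the core.

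\subsection{Results on the core}
Let $A$ be the adjacency matrix of the core. Then
\[
\mathsf H=\begin{pmatrix}H&B\\B^*&0\end{pmatrix},\qquad H:=hA,\qquad B_{yx}:=h\,\#\{i:y_{xi}=y\}.
\]
Denote the eigenvalues of $H$ by $\lambda_1^0\ge\lambda_2^0\ge\cdots$. Set $S:=h^2A$, $\Pi:=\one\one^*/N$ and $\alpha:=S\one$. With $\eta:=\im z$ and $G:=(H-z)^{-1}$, define
\[
a_x:=G_{xx},\quad m:=\av a,\quad\Gamma_x^2:=\frac1N\sum_y|G_{xy}|^2,\quad\Gamma:=\|G\|,\quad M:=\frac1{N^2}\sum_{x,y}|G_{xy}|^3 .
\]
The Ward identity gives $\Gamma_x^2=\im a_x/(N\eta)$ and $\Gamma^2=\im m/(N\eta)$.

Let $\phi(t)=t-t^2+\cdots$ be the solution of $\phi+\phi^2=t$ near $0$. For $f\in\C^N$ with $|f|_\infty\lesssim1$, define
\begin{equation}\label{F}
F_x(f,z):=1+zf_x+\sum_yA_{xy}\,\phi(h^2f_xf_y).
\end{equation}
We call $F=0$ the \emph{tree equation}. We parametrize its solutions by $\xi=z+\av f$. For a small constant $\delta=\delta(\epsilon,R)$, let
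\[
\mathbb U:=\{\xi:\dist(\xi,[1,R])<\delta\},\qquad\mathbb D:=\{z:\dist(z,[2,R])\le\delta^3\}.
\]
The constructions below work with $3\delta$ in place of $\delta$ in $\mathbb U$, so we may differentiate estimates in $\xi$ using Cauchy's formula. We write $m_{\rm sc}$ for the Stieltjes transform of the semicircle law, and $A^U$ for the graph $A$ without the edges incident to a set $U$.

\begin{lemma}[A priori estimates]\label{lem:apriori}
For every fixed $D$ there is an event $\Omega$ with $\P(\Omega^c)\le N^{-D}$ on which the following hold, with constants depending on $D$.
\begin{enumerate}
\item[(a)] We have $\|S-\Pi\|_\op\lesssim h$. At most $N^{\gamma+2\tau}$ vertices have degree $\Delta$. For $r\le r_*:=\lfloor\log N/(2\log d)\rfloor$, the ball $B_r(x)$ induces a tree for all but $N^\tau d^{2r}$ vertices $x$.
\item[(b)] There is a holomorphic $g:\mathbb U\to\C^N$, real on the real axis and not depending on $D$, such that $F(g(\xi),\zeta(\xi))=0$ with $\zeta(\xi):=\xi-\av{g(\xi)}$. Uniformly in $x$ and $\xi$,
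\begin{equation}\label{g}
g_x=-\frac1{\xi-(\alpha_x-1)/\xi}+o(1),\qquad|g_x|\asymp1,\qquad\|g+1/\xi\|\lesssim h .
\end{equation}
\item[(c)] For $2-\epsilon/4\le\re z\le R+1$ and $N^{-1+\tau}\le\eta\le2$, we have $|G_{xy}|\lesssim1$, $|a_x|\asymp1$ and $\|a-m_{\rm sc}\|=o(1)$.
\end{enumerate}
For a deterministic set $U$ with $|U|\le d^3$, (a) and (b) also hold for $A^U$ with probability $1-N^{-D}$.
\end{lemma}

We record some consequences on $\Omega$. Since $\zeta=\xi+1/\xi+O(h)$, the function $\zeta$ has a unique critical point $\xi_*=1+O(h)$, which is real.

\begin{lemma}\label{lem:cover}
On $\Omega$ we have $\zeta(\xi_*)=L$.
\end{lemma}

Hence there is a holomorphic function $\psi$, real on the real axis, with
\begin{equation}\label{psi}
\zeta=L+\psi^2,\qquad\psi(\xi)=(\xi-\xi_*)\bigl(\xi^{-1/2}+O(h)\bigr),\qquad\im\psi\asymp\im\xi\quad(\im\xi>0).
\end{equation}
By (c), the eigenvectors of $H$ with eigenvalue in $[2-\epsilon/4,R+1]$ satisfy $q\lesssim N^{-1+\tau}$. Also $\Gamma^2\gtrsim1/N$. The spectral theorem therefore gives, for $z\notin\spec H$ within $2\delta^3$ of $[2,R]$,
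\begin{equation}\label{ward}
\Gamma_x^2\lesssim N^\tau\Gamma^2,\qquad|\partial_zG_{xy}|\lesssim N^{1+\tau}\Gamma^2,\qquad|\partial_zm|\le N\Gamma^2 .
\end{equation}

Our spectral parameter is random. For deterministic $w$ we always set
\begin{equation}\label{param}
z:=L+\theta^2w,\qquad\xi:=z+m(z),\qquad v:=a(z)-g(\xi).
\end{equation}
By (c), $\xi\in\mathbb U$ if $2+\theta^2w\in\mathbb D$ and $\im w\gtrsim1$. Let
\[
\mathbb S:=\{w:2+\theta^2w\in\mathbb D,\ \re\sqrt w\ge N^{\tau/2}\}.
\]

\begin{theorem}[The edge of the core]\label{thm:core}
Let $D$ be large enough.
\begin{enumerate}
\item[(i)] The sequence $(N^{2/3}(\lambda^0_{j+1}-L))_{j\ge1}$ converges to $(\mathfrak a_j)_{j\ge1}$ in finite-dimensional distributions.
\item[(ii)] There is an event $\Omega'\subset\Omega$ of high probability on which, for all $w\in\mathbb S$, we have $z\notin\spec H$, $\xi\in\mathbb U$,
\[
\Gamma\lesssim\theta,\qquad\psi(\xi)=(1+o(1))\sqrt{z-L}.
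\]
Uniformly in $w\in\mathbb S$ we have $\E[1_{\Omega'}\|v\|^2]\lesssim N^{2\tau}\theta^2$, and $\E[1_{\Omega'}M]\lesssim N^{3\tau}\theta^3$ if $\im w\ge1$.
\item[(iii)] For fixed real $w$, with high probability $\Gamma+\|v\|+|\xi-\xi_*|\le N^{2\tau}\theta$.
\end{enumerate}
\end{theorem}

For a hub $x$, define
\[
V_x(z):=z+h^2\sum_ig_{y_{xi}}(\xi),\qquad V_x^*:=L+h^2\sum_ig_{y_{xi}}(\xi_*).
\]

\begin{proposition}[Local limit theorem]\label{prop:llt}
With high probability, $L=2+h^2+o(h^2)$ and the core has the following properties.
\begin{enumerate}
\item[(i)] For $t\ge\theta$ we have $\mathbf P(|V_x^*|\le t)\lesssim dt$, also conditionally on $d_x$ and on any two of the $y_{xi}$.
\item[(ii)] Under $\mathbf P$, the process $\sum_x\delta_{\sigma V_x^*/2}$ converges to the Poisson process of unit intensity on $\mathbb R$.
\end{enumerate}
\end{proposition}

We shrink $\Omega'$ so that these conclusions hold on it, and for the rest of this section we assume that the core lies in $\Omega'$.

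\subsection{The Schur complement on the hubs}
The hub block of $(\mathsf H-z)^{-1}$ is $-W(z)^{-1}$, where
\[
W(z):=z+B^*G(z)B=\diag(V_x(z))+Z(z).
\]
For $x\ne x'$ the entries of $Z$ are
\[
Z_{xx'}=h^2\sum_{i,j}G_{y_{xi}y_{x'j}},\qquad Z_{xx}=h^2\sum_{i\ne j}G_{y_{xi}y_{xj}}+h^2\sum_iv_{y_{xi}}.
\]
Set $r_0:=N^{-\gamma-2\tau}$. The event $\Xi$ on which
\begin{equation}\label{Xi}
\sum_x\frac1{|V_x^*|}\le\frac1{3r_0},\qquad h^2\sum_ig_{y_{xi}}(\xi)=-\frac{d_x}{d\,\xi}+o(1)\quad\text{for all $x$ and }\xi\in\mathbb U
\end{equation}
has high probability. Indeed, by Proposition \ref{prop:llt}(i), with high probability no $|V_x^*|$ is below $\theta$, and $\mathbf E\sum_x(|V_x^*|+\theta)^{-1}\le nN^{o(1)}$. The second condition follows from \eqref{g} and the exponential moment bound \eqref{bennett} applied to $|\alpha_y-1|$.

For $r_0\le r\lesssim1$ we use the weighted norm
\[
\|Y\|_{(r)}:=\|\omega^{-1/2}Y\omega^{-1/2}\|_\op,\qquad\omega:=\diag(\omega_x),\qquad\omega_x:=|V_x^*|+r .
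\]

\begin{lemma}\label{lem:Z}
For $w$ as in Theorem \ref{thm:core}(ii) or (iii), on the events described there,
\begin{equation}\label{Z2}
\mathbf E\|Z\|_{(r)}^2\le N^{2\gamma+4\tau}(\Gamma^2+\|v\|^2).
\end{equation}
For $w\in\mathbb S$ we also have
\begin{equation}\label{Z3}
\mathbf P\bigl(\Xi,\ \|Z\|_{(r)}>N^{-\tau}\bigr)\le\frac{N^{4\tau}}r\bigl(n(\Gamma^2+\|v\|^2)+n^2M\bigr).
\end{equation}
\end{lemma}

\begin{proof}
By Proposition \ref{prop:llt}(i), $\mathbf E\,\omega_x^{-\beta}\le N^{o(1)}r^{1-\beta}$ for $1\le\beta\le2$, also given two neighbours of $x$. Each entry of $Z$ is a sum of $N^{o(1)}$ terms, and each term involves at most two neighbours. Let $U_{xx'}:=|Z_{xx'}|^2/(\omega_x\omega_{x'})$, and let $\mathbf E_x$ be the expectation over the hub $x$. Conditioning on the neighbours involved and using \eqref{ward}, we get for $x\ne x'$
\[
\mathbf EU_{xx}\le N^{o(1)}\frac{\Gamma^2+\|v\|^2}r,\quad\mathbf EU_{xx'}\le N^{o(1)}\Gamma^2,\quad\mathbf E_{x'}U_{xx'}\le\frac{N^{2\tau}\Gamma^2}{\omega_x},\quad\mathbf EU_{xx'}^{3/2}\le N^{o(1)}\frac Mr .
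\]
The bound $\|Z\|^2_{(r)}\le\sum_{x,x'}U_{xx'}$ gives \eqref{Z2}.

For \eqref{Z3}, we treat $\sum_xU_{xx}$ by Markov's inequality. For $x\ne x'$ put $\tilde U_{xx'}:=(1-\mathbf E_x)(1-\mathbf E_{x'})U_{xx'}$. On $\Xi$,
\[
\sum_{x\ne x'}U_{xx'}\le\sum_{x\ne x'}\tilde U_{xx'}+O(nN^{2\tau}\theta^2/r_0),
\]
and the last term is $o(N^{-2\tau})$. Martingale differences satisfy $\mathbf E|\sum X_i|^{3/2}\le2\sum\mathbf E|X_i|^{3/2}$ by \cite{vBE}. We apply this first in $x'$, and then in $x$ given the hub $x'$. This yields $\mathbf E|\sum_{x<x'}\tilde U_{xx'}|^{3/2}\le N^{o(1)}n^2M/r$, and Markov's inequality concludes the proof.
\end{proof}

\subsection{Eigenvalues}\label{sec:val}
We first prove Theorem \ref{thm:val} with $k$ replaced by
\[
k':=2+\#\{x:V_x^*<0\}.
\]
For real $E\notin\spec H$, the additivity of inertia under Schur complements gives
\begin{equation}\label{inertia}
\#\{i:\lambda_i>E\}=\#\{i:\lambda_i^0>E\}+\#\{\text{negative eigenvalues of }W(E)\}.
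\end{equation}
The last term equals $\#\{x:V_x(E)<0\}$ whenever $\|Z(E)\|_{(r_0)}<\min_x|V_x(E)|/\omega_x$. For the two choices of $E$ below, \eqref{Z2} and Theorem \ref{thm:core} give $\|Z(E)\|_{(r_0)}\le N^{-\tau}$ with high probability.

Let $E=L+t\theta^2$ with $t\in\mathbb R$ fixed. With high probability $|V_x(E)-V_x^*|\lesssim N^{2\tau}\theta\ll r_0$, while $|V_x^*|\ge3r_0$ on $\Xi$. So the last term of \eqref{inertia} is $k'-2$, and for all $j\ge1$
\begin{equation}\label{below}
\lambda_{k'+j-1}>E\iff\lambda^0_{j+1}>E.
\end{equation}

Now let $E=L+t^2/\sigma^2$ with $t>0$ fixed. Theorem \ref{thm:core}(ii) gives $\xi-\xi_*=(1+o(1))t/\sigma$. By \eqref{Xi},
\[
V_x(E)=V_x^*+(d_x/d+o(1))\,t/\sigma,\qquad V_x^*=2-d_x/d+o(1).
\]
In particular $d_x/d=2+o(1)$ whenever $|V_x^*|\lesssim1/\sigma$. Let $c_N\to0$ slowly enough. By Proposition \ref{prop:llt}(ii), with high probability no point $\sigma V_x^*/2$ lies within $c_N$ of $-t$. Then $|V_x(E)|\gtrsim c_N\omega_x$ for all $x$, and $V_x(E)<0$ exactly when $\sigma V_x^*/2<-t$. Only $\lambda_1^0$ exceeds $E$, so
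\begin{equation}\label{above}
\lambda_{k'-j}\le E\iff\#\{x:-t\le\sigma V_x^*/2<0\}\ge j.
\end{equation}

With high probability, \eqref{below} and \eqref{above} hold for any finite set of values of $t$. The right-hand side of \eqref{below} depends only on the core, and Proposition \ref{prop:llt}(ii) holds conditionally on the core. Together with Theorem \ref{thm:core}(i), this proves the joint convergence in Theorem \ref{thm:val} for $k'$. In particular, with high probability,
\begin{equation}\label{E0}
\lambda_{k'}<E_0<\lambda_{k'-1},\qquad E_0:=L+N^{2\tau}\theta^2 .
\end{equation}

\subsection{Eigenvectors}
Let $u$ be a normalized eigenvector of $\mathsf H$ with eigenvalue $\lambda$, core part $u^0$ and hub part $u^1$. We show that with high probability, simultaneously for all such $u$,
\begin{equation}\label{dich}
q(u)\lesssim N^{3\tau}\theta\quad\text{if }0\le\lambda\le E_0,\qquad q(u)\gtrsim r_0\quad\text{if }E_0\le\lambda\le R-1.
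\end{equation}
By \eqref{E0}, this implies $k=k'$ with high probability, which completes the proof of Theorem \ref{thm:val}. Since $k$ does not depend on $\epsilon$, it also proves Theorem \ref{thm:vec}.

\medskip\noindent\emph{Below $E_0$.}
By \cite[Theorem 1.1(ii)]{ADK3}, if $b>1$ and $\kappa>0$ is fixed, then with high probability all eigenvectors with $|\lambda|\le2-\kappa$ satisfy $q(u)\le N^{-1+\kappa}$. As $\frac23b_*>1$, we may assume $\lambda\ge L-\delta^3/2$.

Consider $w_j:=N^{2\tau}(1+\ii j)^2\in\mathbb S$ for the integers $j\ge1$ with $\theta^2|w_j|\le\delta^3$. The corresponding points $z_j$ have $\eta_j=2jN^{2\tau}\theta^2$, and $|\lambda-z_j|\lesssim\eta_j$ for some $j$. Set $r_j:=r_0+jN^\tau\theta$. By \eqref{Z3} and Theorem \ref{thm:core}(ii), the probability that $\|Z(z_j)\|_{(r_j)}>N^{-\tau}$ for some $j$ is at most
\[
o(1)+C\sum_j\frac{N^{4\tau}}{jN^\tau\theta}\bigl(nN^{2\tau}\theta^2+n^2N^{3\tau}\theta^3\bigr)=o(1).
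\]
At $z_j$ we have $\im\xi\asymp|\xi-\xi_*|\asymp jN^\tau\theta$. So \eqref{Xi} gives $|V_x(z_j)-V_x^*|\lesssim jN^\tau\theta\lesssim\im V_x(z_j)$, and therefore $|V_x(z_j)|\gtrsim|V_x^*|+r_j$. A Neumann series now yields $|(W(z_j)^{-1})_{xx}|\lesssim1/r_j$. Hence for every hub $x$,
\[
u(x)^2\lesssim\eta_j\im(\mathsf H-z_j)^{-1}_{xx}\lesssim\eta_j/r_j\lesssim N^\tau\theta .
\]
On the core, the eigenvalue equation reads
\[
u^0=(\lambda-z_j)G(z_j)u^0-G(z_j)Bu^1 .
\]
By the Ward identity, the entries of the first term are $O(\sqrt{\eta_j})$, and $\eta_j\lesssim N^\tau\theta$. For the second term, note that $h\sum_{x,i}|G_{yy_{xi}}|$ is, given the $d_x$, a sum of independent bounded variables with total mean $O(ndN^\tau\theta)=o(1)$. So it is at most $N^\tau$ for all $y$ and $j$, with very high probability. This proves the first half of \eqref{dich}.

\medskip\noindent\emph{Above $E_0$.}
Here $\lambda\notin\spec H$, and so
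\begin{equation}\label{eigeq}
u^0=-G(\lambda)Bu^1,\qquad W(\lambda)u^1=0,\qquad(u^1)^*W'(\lambda)u^1=1 .
\end{equation}
With high probability all $y_{xi}$ are distinct, so that $\|B\|_\op^2\le3$. If $\lambda\ge L+\delta^3/4$, then $\|G(\lambda)\|_\op\lesssim1$, and hence $1\lesssim|u^1|_2^2\le nq(u)$.

Otherwise $\lambda-L\in[t,2t]$ for one of $O(\log N)$ dyadic scales $t\in[N^{2\tau}\theta^2,\delta^3/4]$. Let $r:=r_0+C_1\sqrt t$ with a large constant $C_1$. The disc $|z-L-3t/2|\le t$ corresponds to a subset of $\mathbb S$, and on it $|V_x(z)-V_x^*|\lesssim\sqrt t$. By \eqref{Z2}, with high probability the average of $\|Z\|_{(r)}$ over the boundary circle is $o(1)$ for every $t$. Apply Cauchy's formula to $W-\diag(V^*)$. For $C_1$ large it gives
\[
\|W(\lambda)-\diag(V^*)\|_{(r)}\le\tfrac14,\qquad\|W'(\lambda)\|_{(r)}\lesssim1/t .
\]
Put $f:=\omega^{1/2}u^1$ and $I:=\{x:|V_x^*|\le r\}$. By \eqref{eigeq}, $|f|_2^2\gtrsim t$ and $|(V^*/\omega)f|_2\le\frac14|f|_2$. Outside $I$ we have $|V_x^*|/\omega_x\ge\frac12$, so at least three quarters of $|f|_2^2$ is carried by $I$.

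In particular $I\ne\emptyset$, so \eqref{Xi} gives $r\ge3r_0$ and hence $r\asymp\sqrt t$. It also gives $|I|\le r/r_0$. Thus
\[
t\lesssim r|I|\,q(u)\lesssim t\,q(u)/r_0,
\]
which proves the second half of \eqref{dich}. \qed

\section{The tree equation: stability and locality}\label{sec:tree}

This section is deterministic. All graphs have maximal degree at most $\Delta$ and satisfy Lemma \ref{lem:apriori}(a),(b). Write
\begin{equation}\label{Sigma}
F_x(f,z)=1+f_x\bigl(z+\av f+\Sigma_x(f)\bigr),\qquad\Sigma_x(f):=\sum_yA_{xy}\frac{\phi(h^2f_xf_y)}{f_x}-\av f .
\end{equation}
On bounded vectors, $\Sigma(f)=(S-\Pi)f+O(h^2)$. The Jacobian of $\Sigma$ differs from $S-\Pi$ entrywise by $O(h^2)(I+S)$. So it has norm $O(h)$ on $\ell^2$ and $O(1)$ on $\ell^1$. We define
\[
\ell_x:=g_x'/g_x,\qquad\text{so that}\qquad|\ell|_\infty\lesssim1,\quad\|\ell+1/\xi\|\lesssim h .
\]

\begin{lemma}[Stability]\label{lem:stab}
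Suppose that $|f|_\infty\lesssim1$ and $\xi:=z+\av f\in\mathbb U$. Put $\cE:=F(f,z)$, $v:=f-g(\xi)$ and $P:=z-\zeta(\xi)$. Then
\[
\|v\|\lesssim\|\cE\|,\qquad|v|_1\le N^{o(1)}|\cE|_1,\qquad P=\av{\ell\cE}+O(h\|\cE\|^2).
\]
\end{lemma}

\begin{proof}
Since $\xi+\Sigma(g)=-1/g$, \eqref{Sigma} gives
\[
v=-g\cE+gf\,(\Sigma(f)-\Sigma(g))=-g\cE+Tv,
\]
where the matrix $T$ has norm $O(h)$ on $\ell^2$ and $O(1)$ on $\ell^1$. This gives the first bound. The $\ell^1$ norm of $T^j$ is at most $\min(C^j,\sqrt N(Ch)^j)$, and the sum over $j$ is $N^{o(1)}$. This gives the second.

Let $\mathsf J$ be the Jacobian of $F(\cdot,\zeta)$ at $g$. By Taylor expansion,
\[
\av{\ell\cE}=P\av{\ell f}+\av{\ell\,\mathsf Jv}+\av{\ell v\,Sv}+O(h^2\|v\|^2).
\]
The matrix $\mathsf J\diag(g)$ is symmetric, and differentiating $F(g,\zeta)=0$ gives $\mathsf Jg'=-\zeta'g$. Hence $\mathsf J^{\mathsf T}\ell=-\zeta'\one$. Moreover $\av v=-P$ and $\av{\ell g}=1-\zeta'$. The three terms above are therefore
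\[
P(1-\zeta'+\av{\ell v}),\qquad\zeta'P,\qquad-P\av{\ell v}+O(h\|v\|^2).
\]
Their sum is $P+O(h\|v\|^2)$.
\end{proof}

For an edge $xy$, let $g_{x\to y}:=g_x/(1+\phi(h^2g_xg_y))$. Then $h^2g_xg_{y\to x}=\phi(h^2g_xg_y)$, and the tree equation becomes the cavity recursion
\begin{equation}\label{cavity}
-\frac1{g_x}=\zeta+h^2\sum_{y\sim x}g_{y\to x},\qquad-\frac1{g_{x\to y}}=\zeta+h^2\sum_{i\sim x,\,i\ne y}g_{i\to x}.
\end{equation}

\begin{lemma}[Locality]\label{lem:loc}
Let $\tilde A$ differ from $A$ in $j\le N^{o(1)}$ edges. The following hold uniformly in $\xi\in\mathbb U$.
\begin{enumerate}
\item[(i)] $|\tilde g-g|_1\le N^{o(1)}$, $\ |\tilde\ell-\ell|_2\lesssim jh^2$, and $|\tilde\zeta-\zeta|+|\tilde L-L|+|\tilde\xi_*-\xi_*|\lesssim jh^2/N$.
\item[(ii)] Suppose that all $j$ edges are added, and that $xy$ is one of them. Suppose that, in $A$, the ball $B_r(x)$ with $r\le r_*$ induces a tree, does not contain $y$, and meets no other added edge. Then $|\tilde g_{x\to y}-g_x|\le N^{o(1)}d^{-r}$.
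\end{enumerate}
\end{lemma}

\begin{proof}
For (i), apply Lemma \ref{lem:stab} with $f=\tilde g(\xi)$ and $z=\tilde\zeta(\xi)$. Here $|\cE|_1\lesssim jh^2$ and $|\cE|_\infty\lesssim1$. This bounds $\tilde g-g$ and $\tilde\zeta-\zeta$, and Cauchy's formula gives the rest.

For (ii), root the tree at $x$. Let $\delta_x:=|\tilde g_{x\to y}-g_x|$, and for any other vertex $i$ with parent $i'$ let $\delta_i:=|\tilde g_{i\to i'}-g_{i\to i'}|$. By \eqref{cavity}, every $i$ of depth less than $r$ satisfies
\[
\delta_i\le C|\tilde\zeta-\zeta|+Ch^2\sum_{\text{children }c\text{ of }i}\delta_c .
\]
By (i), the sum of $\delta_i$ over depth $r$ is at most $N^{o(1)}$. Iterating gives $\delta_x\le C^rN^{o(1)}(N^{-1}+d^{-r})$, and $C^r=N^{o(1)}$.
\end{proof}

We apply this with a single added edge $xy$. Let $r_{xy}$ be the largest $r\le r_*$ such that $B_r(x)$ and $B_r(y)$ induce trees and $\dist(x,y)>r$. By \eqref{cavity},
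\[
\tilde g_x=\frac{\tilde g_{x\to y}}{1-h^2\tilde g_{x\to y}\tilde g_{y\to x}}=\frac{g_x}{1-h^2g_xg_y}+O(N^{o(1)}d^{-r_{xy}}).
\]
By Lemma \ref{lem:apriori}(a), at most $N^{1+2\tau}d^{2r}$ pairs have $r_{xy}=r$. Taking logarithmic derivatives, we conclude that
\begin{equation}\label{ellupdate}
\tilde\ell_x+\tilde\ell_y=(\ell_x+\ell_y)\,\frac{1+h^2g_xg_y}{1-h^2g_xg_y}+\mathrm{err}_{xy},\qquad\|\mathrm{err}\|\le N^{-1/2+2\tau}.
\end{equation}

\section{Loop equations: Proof of Theorem \ref{thm:core}}\label{sec:loop}

Fix $K\ge1$. In this section and the next, $z,\xi,v$ are given by \eqref{param} with $w$ in
\[
\mathbb W:=\{w:2+\theta^2w\in\mathbb D,\ \im w\ge1/K,\ \re\sqrt w\ge1/K\}.
\]
We write $\EO X:=\E[1_\Omega X]$. We choose $D$ large in terms of the moments under consideration, and drop errors $O(N^{C-D})$ with $C$ independent of $D$. Define
\[
P:=z-\zeta(\xi),\qquad\cE:=F(a,z),\qquad\Psi:=\theta+\Gamma,\qquad\Phi:=\Psi+\|\cE\| .
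\]
The identity $(H-z)G=I$ gives
\begin{equation}\label{exy}
\cE_x=\sum_yA_{xy}e_{xy},\qquad e_{xy}:=hG_{xy}+\phi(h^2a_xa_y).
\end{equation}
On $\Omega$ we have $N\eta\gtrsim1/\theta$ and $|\im g_x|\lesssim\im\xi$. So the Ward identity and Lemma \ref{lem:stab} give
\begin{equation}\label{basic}
\Gamma_x^2\lesssim\theta,\qquad\|v\|\lesssim\|\cE\|,\qquad\|(\Gamma_x^2)_x\|\lesssim\Gamma^2+\theta\|v\|\lesssim\Psi\Phi .
\end{equation}
Moreover $(H-z)\one=h^{-1}\one+f$ with $\|f\|\lesssim1$, so that $G\one=h(\one-Gf)$. Since $\|G\|_\op\le N\Gamma$ and $G$ is symmetric,
\begin{equation}\label{G1}
\|G\one\|\lesssim hN\Gamma,\qquad|\av{G\one}|\lesssim h^2N\Gamma .
\end{equation}

\subsection{Resampling a vertex}
Call $X:\Omega\to[N^{-C},N^C]$ \emph{stable} if $X(\tilde A)\asymp X(A)$ whenever $A,\tilde A\in\Omega$ differ only in the edges at one vertex. Here each graph is evaluated at its own $z$, with $w$ held fixed.

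\begin{lemma}\label{lem:row}
The function $\Gamma$ is stable, and $|\tilde\xi-\xi|\lesssim N^\tau\Gamma^2$ for $A,\tilde A$ as above. For stable $X$,
\[
\EO[X\Phi^2]\lesssim\EO[X\Psi^2].
\]
Moreover $\EO M\lesssim N^{3\tau}\EO\Psi^3$.
\end{lemma}

\begin{proof}
Let $G^{(x)}$ be the resolvent of the minor without the vertex $x$. We use the standard identities
\begin{equation}\label{minor}
G^{(x)}_{yi}=G_{yi}-\frac{G_{yx}G_{xi}}{a_x},\qquad G_{xy}=-ha_x\sum_iA_{xi}G^{(x)}_{iy}\qquad(y,i\ne x).
\end{equation}
By \eqref{ward}, $N^{-1}(\tr G-\tr G^{(x)})=(G^2)_{xx}/(Na_x)=O(N^\tau\Gamma^2)$, which is $o(\im m)$. By Lemma \ref{lem:loc}, $|\tilde z-z|\lesssim1/N$. The first two claims follow. By \eqref{minor}, $G^{(x)}$ also satisfies \eqref{ward}, and $\|G^{(x)}\|\asymp\Gamma$. It satisfies \eqref{G1} by the same proof. Finally, by \eqref{minor} and \eqref{ward}, $M+\Gamma^3$ is comparable to its analogue for $G^{(x)}$, and hence it is stable.

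Now condition on the minor. Outside an event of probability $2N^{-D}$, the conditional probability of $\Omega$ is at least $1/2$. In that case the row $(A_{xy})_y$ consists of independent Bernoulli variables conditioned on an event of probability $1-o(1)$. Fix a reference row leading to $\Omega$. We may freeze stable quantities at their reference values. We may also freeze $z$ in $G^{(x)}$, since this changes each entry by $O(N^\tau\Gamma^2)\ll d^{-2}\Gamma$. It remains to estimate expectations $\E_x$ over an independent Bernoulli row.

Let $y\sim x$, and put $Q_y:=\sum_{i\ne y}A_{xi}G^{(x)}_{iy}$, $\ \varsigma:=-hG_{xy}$ and $\phi:=\phi(h^2a_xa_y)$. By \eqref{minor},
\[
\varsigma=h^2a_x(G^{(x)}_{yy}+Q_y),\qquad\phi+\phi^2=h^2a_xG^{(x)}_{yy}+\varsigma^2 .
\]
Hence $e_{xy}=\phi-\varsigma=-h^2a_xQ_y/(1+\phi+\varsigma)$, where $\phi+\varsigma=O(h)$. Therefore
\[
|\cE_x|^2\lesssim h^4\Bigl|\sum_yA_{xy}Q_y\Bigr|^2+h^4\sum_yA_{xy}|Q_y|^2 .
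\]
Let $\mathsf G$ be the off-diagonal part of $G^{(x)}$. The expectation $\E_x$ of the right-hand side is at most
\[
Ch^4\bigl(p^2N^2\|\mathsf G\|^2+p^3N\|\mathsf G\one\|^2+p^4N^2|\av{\mathsf G\one}|^2\bigr)\lesssim\Gamma^2,
\]
by \eqref{G1}. Averaging over $x$ proves the bound on $\Phi^2$.

For $M$, Rosenthal's inequality and \eqref{ward} give
\[
\E_x\Bigl|h\sum_iA_{xi}G^{(x)}_{iy}\Bigr|^3\lesssim N^{3\tau}\Gamma^3+\frac hN\sum_i|G^{(x)}_{iy}|^3 .
\]
Using \eqref{minor} and averaging over $x$ and $y$, we get $\EO M\lesssim N^{-1}+N^{3\tau}\EO\Gamma^3+h\,\EO M$. The last term can be absorbed.
\end{proof}

\subsection{Integration by parts}
For $A\in\Omega$, call $(x,y)$ \emph{admissible} if $x\ne y$, $A_{xy}=0$, and the graph $A^+$ obtained by adding $xy$ lies in $\Omega$. A superscript $+$ denotes evaluation at $A^+$, with $w$ fixed. Such quantities are arrays indexed by $(x,y)$. Arrays involving them are set to zero on inadmissible pairs.

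Outside an event of probability $O(N^{3-D})$, an inadmissible pair is a diagonal pair, an edge, or has an endpoint of degree $\Delta$. Hence
\begin{equation}\label{inadm}
\text{the fraction of inadmissible pairs is at most }N^{-\tau}\theta^2 .
\end{equation}

\begin{proposition}\label{prop:ibp}
For any function $Y$ on $\Omega$ with $|Y|\le N^C$,
\begin{multline}\label{ibp}
\EO[PY]=\EO\Bigl[\frac1\xi\Bigl(\frac{m'(z)}NY-\frac1h\bigl\langle G_{xy}(Y^+-Y)\bigr\rangle\Bigr)\Bigr]\\
+o(1)\,\EO\Bigl[\Phi^2|Y|+\frac\Phi h\|Y^+-Y\|\Bigr].
\end{multline}
Moreover, for admissible pairs,
\begin{equation}\label{dxi}
\xi^+-\xi=-\frac{2h}N(G^2)_{xy}+O\bigl(h^2(\Gamma_x^2+\Gamma_y^2+\Gamma^2)\bigr).
\end{equation}
\end{proposition}

The proof is given in Section \ref{sec:edge}. Since $\|G^2\|\le\Gamma/\eta$, \eqref{dxi} and \eqref{basic} imply
\begin{equation}\label{dxi2}
\|\xi^+-\xi\|\lesssim h\Psi\Phi .
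\end{equation}

\subsection{Moment estimate}
Set
\[
\Lambda:=|w|^{1/3}+|P|/\theta^2,\qquad\beta:=(|w|+\Lambda)^{1/2}.
\]
By \eqref{psi}, $(\psi(\xi)/\theta)^2=w-P/\theta^2$. Therefore
\begin{equation}\label{root}
|\psi(\xi)|\lesssim\theta\beta,\qquad\min_\pm\bigl|\psi(\xi)/\theta\mp\sqrt w\bigr|\lesssim\Lambda/\beta .
\end{equation}
Using $\im m\le\im\xi\lesssim\im\psi$ and $\im w=2\re\sqrt w\,\im\sqrt w$, we obtain
\begin{equation}\label{GammaL}
\Gamma^2\lesssim\theta^2\Bigl(\frac1{\re\sqrt w}+\frac\Lambda\beta\Bigr).
\end{equation}
In particular,
\begin{equation}\label{PsiL}
\Psi^2\lesssim\theta^2\Lambda^{1/2},\qquad\beta\Psi^2\lesssim\theta^2(|w|^{1/2}+\Lambda)\lesssim\theta^2\Lambda^{3/2}.
\end{equation}

\begin{lemma}\label{lem:mom}
For fixed $\nu\in\mathbb N$, uniformly in $w\in\mathbb W$, we have $\EO\Lambda^{2\nu}\lesssim|w|^{2\nu/3}$.
\end{lemma}

\begin{proof}
We have $|\zeta'(\xi)|\lesssim\theta\beta$. By Lemmas \ref{lem:loc} and \ref{lem:row}, changing $j$ edges at one vertex changes $P$ by $O(jh^2/N+\theta\beta|\tilde\xi-\xi|)$. So by \eqref{PsiL}, $\Lambda$ changes by $O(N^\tau\theta(|w|^{1/2}+\Lambda))$. This is $o(\Lambda)$, because $|w|\lesssim N^{2/3}$. Thus $\Lambda$ and $\beta$ are stable. For a single edge, \eqref{dxi2} gives $\|P^+-P\|\lesssim h\theta\beta\Psi\Phi$.

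Apply \eqref{ibp} with $Y=\bar P|P|^{2\nu-2}$. Bounding all terms by their absolute values and then using Lemma \ref{lem:row}, we get
\[
\EO|P|^{2\nu}\lesssim\EO\bigl[\Psi^2(\theta^2\Lambda)^{2\nu-1}+\theta\beta\Psi^3(\theta^2\Lambda)^{2\nu-2}\bigr].
\]
By \eqref{PsiL}, this implies $\EO\Lambda^{2\nu}\lesssim|w|^{2\nu/3}+\EO\Lambda^{2\nu-1/4}$. Young's inequality concludes the proof.
\end{proof}

\subsection{Conclusion of the proof}
We use the following criterion \cite[Theorem 1.12]{BH}, in the case of the $\mathrm{Airy}_1$ process.

\begin{theorem}[Bourgade--Huang]\label{thm:BH}
Let $s=s_N$ be random Nevanlinna functions whose representing measures are point configurations, extended by $s(\bar w)=\overline{s(w)}$. Let $\Omega_N$ be events of high probability such that $1_{\Omega_N}s(w)$ has finite moments of all orders. Suppose that for each fixed $l\ge1$, uniformly for $w_1,\dots,w_l$ in compact subsets of $\C\setminus\mathbb R$, and with $s_j:=s(w_j)$,
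\begin{equation}\label{loop}
\E\,1_{\Omega_N}\Bigl[\bigl(s'(w_1)+s_1^2-w_1\bigr)\prod_{j\ge2}s_j+2\sum_{j\ge2}\partial_{w_j}\frac{s_1-s_j}{w_1-w_j}\prod_{i\ne1,j}s_i\Bigr]=o(1).
\end{equation}
Then the configurations converge in distribution, in the vague topology, to the $\mathrm{Airy}_1$ process.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:core}(i)]
Take $s(w):=(\xi-\xi_*)/\theta$. It equals $\sum_i(N^{2/3}(\lambda_i^0-L)-w)^{-1}+\theta w$ plus a real constant. Let the $w_j$ range over a compact set. By conjugation we may assume $\im w_1>0$.

By \eqref{root} and Lemma \ref{lem:mom}, the $1_\Omega s_j$ have bounded moments of any given order. We have $\Psi^2\lesssim\theta^2(1+|s|)$, and by Lemma \ref{lem:row} the functions $1+|s_j|$ are stable. At $w=w_1$,
\[
P/\theta^2=w_1-s_1^2\bigl(1+O(h+\theta|s_1|)\bigr),\qquad\frac1\xi=1+O(h+\theta|s_1|),\qquad\frac{m'(z)}N=\theta^2s'(w_1)-\theta^3 .
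\]
Apply \eqref{ibp} at $w_1$ with $Y=\prod_{j\ge2}s_j$. By \eqref{dxi2} and Lemma \ref{lem:row}, its error term is $o(\theta^2)$.

To evaluate the main term, we expand $Y^+-Y$ to first order and insert \eqref{dxi}. By Lemma \ref{lem:row}, the higher order terms carry an extra factor $N^\tau\theta$. By \eqref{basic}, the error in \eqref{dxi} carries an extra factor $h$, and so does the change of $\xi_*$. By \eqref{inadm} we may sum over all pairs. Hence, up to an error with expectation $o(\theta^2)$,
\[
-\frac1h\bigl\langle G_{xy}(Y^+-Y)\bigr\rangle=\sum_{j\ge2}\frac{2\tr G(z_1)G(z_j)^2}{N^3\theta}\prod_{i\ne1,j}s_i=2\theta^2\sum_{j\ge2}\partial_{w_j}\frac{s_1-s_j}{w_1-w_j}\prod_{i\ne1,j}s_i .
\]
This proves \eqref{loop} with $\Omega_N=\Omega$, provided $D$ is large in terms of $l$. The function $s$ does not depend on $D$ and is polynomially bounded. So letting $D\to\infty$ slowly gives one sequence $\Omega_N$ that works for all $l$. Theorem \ref{thm:BH} now gives vague convergence.

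It remains to exclude eigenvalues that escape to $+\infty$. If $H$ has an eigenvalue within $\theta^2$ of $L+j\theta^2$, then $\Gamma^2\ge\theta^2/2$ at $w=j+\ii$. For large $j$, \eqref{GammaL} then forces $\Lambda\gtrsim\sqrt j$. By Lemma \ref{lem:mom} with $\nu=6$, this has probability $O(j^{-2})$ on $\Omega$. Summing over $j$, the probability of an eigenvalue in $[L+t\theta^2,R-1]$ is $O(1/t)+o(1)$. By interlacing, $\lambda_2^0\le R-1$ with high probability, while $\lambda_1^0\ge\sqrt d-C$. This proves (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:core}(ii) and (iii)]
By \eqref{PsiL} and \eqref{GammaL} we have $\Psi^2\lesssim\theta^2(1+\Lambda|w|^{-1/2})$. So Lemmas \ref{lem:row} and \ref{lem:mom} give
\begin{equation}\label{vM}
\EO[\Gamma^2+\|v\|^2]\lesssim\theta^2,\qquad\EO M\lesssim N^{3\tau}\theta^3\qquad(w\in\mathbb W).
\end{equation}
Take $K=1$. Let $\Omega'\subset\Omega$ be the event that $\lambda^0_2\le L+N^{\tau/2}\theta^2$ and $\Lambda\le N^{\tau/20}|w|^{1/3}$ for all $w\in\mathbb W$. It has high probability by (i), Lemma \ref{lem:mom} with large $\nu$, and a union bound over a grid.

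On $\Omega'$ we have $\Lambda/\beta=o(1)$ on $\mathbb S\cap\mathbb W$. So $\Gamma\lesssim\theta$ there, and $\psi(\xi)=\pm(1+o(1))\sqrt{z-L}$. The sign is constant on this connected set. It is $+$ at distance of order one from $L$, by Lemma \ref{lem:apriori}(c).

If $w\in\mathbb S$ and $0\le\im w<1$, we compare $z$ with $z':=\re z+\ii\theta^2$. The segment between them has distance at least $\theta^2$ from $\spec H$, so $\Gamma\lesssim\theta$ on it. By \eqref{ward}, $\xi$ changes by $O(\theta)$ and $v$ by $O(N^\tau\theta)$ along it. Together with \eqref{vM} and conjugation, this proves (ii).

For (iii) we use the same segment. With high probability $\Gamma+\|v\|+|\xi-\xi_*|\le\theta\log N$ at $z'$. By (i), with high probability $\dist(z,\spec H)\ge\theta^2/\log N$. Then $\Gamma\lesssim\theta(\log N)^2$ on the segment, and \eqref{ward} gives the claim.
\end{proof}

\section{Adding an edge: Proof of Proposition \ref{prop:ibp}}\label{sec:edge}

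We write $O_1(X)$ and $O_2(X)$ for arrays whose normalized $L^1$ or $L^2$ norm is $O(X)$. The norm is taken over admissible pairs $(x,y)$, and over a third vertex $i$ when it is present. We use repeatedly that $N^{-1/2+2\tau}+N^\tau\Gamma^2\lesssim h^2\Psi$.

Adding an admissible edge multiplies the probability of a graph by $p/(1-p)$. So for polynomially bounded $X_{xy}$, up to the errors that we drop,
\begin{equation}\label{palm}
\EO\sum_{x,y}A_{xy}X_{xy}=\frac p{1-p}\,\EO\sum_{(x,y)\text{ admissible}}X_{xy}^+ .
\end{equation}
Below, the factor $(1-p)^{-1}$ only produces terms covered by the error in \eqref{ibp}, and we omit it.

\subsection{The effect of one edge}
By Lemma \ref{lem:loc}, $|z^+-z|\lesssim h^2/N$. Expand $G(z^+)-G(z)=\sum_{j\ge1}(z^+-z)^jG^{j+1}$ and take absolute values. The result is a majorant that does not depend on the added edge, and it gives
\begin{equation}\label{shift}
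G_{yi}(z^+)-G_{yi}(z)=O(h^2\Gamma_y\Gamma_i),\qquad G_{yi}(z^+)-G_{yi}(z)=O_2(h^2\theta\Gamma).
\end{equation}
The same bounds hold for the $xy$ entry.

In the next two displays, $G$ and $a$ are evaluated at $z^+$. Put $c:=hG_{xy}$, $\ t:=h^2a_xa_y$ and $\mathcal D:=(1+c)^2-t$. The rank-two resolvent formula gives
\begin{equation}\label{rank2}
G^+_{yi}=\frac{(1+c)G_{yi}-ha_yG_{xi}}{\mathcal D},\qquad a_x^+=\frac{a_x}{\mathcal D},\qquad\tr G^+=\tr G-\frac{\partial_z\mathcal D}{\mathcal D},
\end{equation}
and $a_i^+-a_i=O(h|G_{xi}|^2+h|G_{yi}|^2)$. The last formula in \eqref{rank2}, with $|(G^2)_{xy}|\le N\Gamma_x\Gamma_y$ and \eqref{shift}, proves \eqref{dxi}. Moreover,
\begin{equation}\label{eplus}
e^+_{xy}=\frac{c+c^2-t}{\mathcal D}+\phi\Bigl(\frac t{\mathcal D^2}\Bigr)=\frac c{1+t}-c^2+O(h|c|^2).
\end{equation}
Indeed, the middle expression is holomorphic in $(c,t)$ near $0$. At $c=0$ it vanishes and has $c$-derivative $1/(1+t)$. At $t=0$ it equals $c/(1+c)$.

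\subsection{The main terms}
From now on $G$ and $a$ are again evaluated at $z$, and $J_{xy}:=(1-h^2a_xa_y)^{-1}$. By Lemma \ref{lem:stab}, $P=\av{\ell\cE}+O(h\Phi^2)$. By \eqref{exy} and \eqref{palm},
\[
\EO[\av{\ell\cE}Y]=\EO\av{T_{xy}Y^+},\qquad T_{xy}:=\frac d2(\ell_x^++\ell_y^+)\,e^+_{xy}.
\]
We use \eqref{ellupdate}, the bound $|\xi^+-\xi|\lesssim N^\tau\Gamma^2$, and $\|a-g\|\lesssim\Phi$. They give
\[
\ell_x^++\ell_y^+=(\ell_x+\ell_y)(1+h^2a_xa_y)J_{xy}+O_2(h^2\Phi).
\]
With \eqref{eplus} and \eqref{shift}, this yields
\[
T_{xy}=\frac{\ell_x+\ell_y}2\Bigl(\frac{J_{xy}G_{xy}}h-G_{xy}^2\Bigr)+O_1(h\Phi^2).
\]
Next, \eqref{basic} gives
\[
\|(\ell_x+1/\xi)G_{xy}\|^2=\av{|\ell_x+1/\xi|^2\Gamma_x^2}\lesssim h\Phi^2 .
\]
Since $|\ell^+-\ell|_\infty\lesssim h^2$, we also obtain $hT_{xy}=-G_{xy}/\xi+O_2(h^{1/2}\Phi)$.

Now write $Y^+=Y+(Y^+-Y)$. Use the first expansion of $T$ for the term $Y$ and the second for $Y^+-Y$. In the former, extend the average to all pairs by \eqref{inadm} and use $\av{G_{xy}^2}=m'(z)/N$. We obtain \eqref{ibp} with the additional term $\EO[\mathcal IY]$, where
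\[
\mathcal I:=\frac1{hN^2}\sum_{x,i}\ell_iJ_{xi}G_{xi}.
\]
This term comes from the nonzero mean of $A$. We remove it by a second integration by parts against a suitable corrector.

\subsection{The corrector}
Let $\iota:\C\to\C$ be smooth, compactly supported, and equal to the identity on a fixed disc containing all $a_x$. Put $J(t,t'):=(1-h^2\iota(t)\iota(t'))^{-1}$, so that $J(a_x,a_y)=J_{xy}$. For $j=1,2$, let $C^j$ be the space of functions on $\C\cong\mathbb R^2$ with the norm $\sum_{i\le j}\sup|\nabla^if|$. Define
\[
\cT f(t):=\frac1N\sum_yJ(t,a_y)\Bigl[\frac1hf\bigl(a_yJ(t,a_y)\bigr)-a_yf\bigl(tJ(t,a_y)\bigr)\Bigr]-zf(t).
\]
The functions $J(t,a_y)-1$ and $tJ(t,a_y)-t$ are $O(h^2)$, together with their derivatives in $t$. Hence $\cT f=h^{-1}\av{f(a)}-\cB f$, where, on both $C^1$ and $C^2$,
\[
\|\cB-z\|_\op\le\av{|a|}+O(h)\le1+o(1),\qquad\cB1=\xi+O(h).
\]
As $|z|\ge3/2$, the operator $\cB$ has a bounded inverse, and $f_0:=\cB^{-1}1=1/\xi+O(h)$. One checks directly that
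\[
\cT^{-1}\varphi=\frac{\av{(\cB^{-1}\varphi)(a)}}{\av{f_0(a)}-h}\,f_0-\cB^{-1}\varphi .
\]
So $\cT^{-1}$ is bounded, and $\cT^{-1}1=h+O(h^2)$. Define the corrector
\[
f(\cdot,t'):=h^{-1}\cT^{-1}J(\cdot,t').
\]
Then $f(\cdot,t')=1+O(h)$ in $C^2$, and $f$ is $O(h)$-Lipschitz in $t'$. It depends only weakly on the graph. Indeed $f^+-f=(\cT^+)^{-1}(\cT-\cT^+)f$, and estimating $\cT-\cT^+$ from $C^2$ to $C^1$ gives
\[
\sup|f^+-f|\lesssim h^{-1}\av{|a^+-a|}+|z^+-z|\lesssim N^\tau\Gamma^2 .
\]

Set $f_{xi}:=f(a_x,a_i)$. From $(H-z)G=I$ we get
\[
\frac1{N^2}\sum_{x,i}\ell_if_{xi}\Bigl(h\sum_yA_{xy}G_{yi}-zG_{xi}\Bigr)=O(1/N).
\]
Multiplying by $Y$ and applying \eqref{palm} yields
\begin{equation}\label{second}
\EO\bigl[h^{-1}\av{\ell_i^+f^+_{xi}G^+_{yi}Y^+}-z\av{\ell_if_{xi}G_{xi}}Y\bigr]=O(N^{-1})\,\EO|Y| .
\end{equation}
By Lemma \ref{lem:loc}, \eqref{shift}, \eqref{rank2} and the bounds on $f$,
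\begin{gather*}
\ell_i^+=\ell_i+O_2(h^2\Psi),\qquad f^+_{xi}=f(a_xJ_{xy},a_i)+O_2(h^2\Psi),\\
G^+_{yi}=J_{xy}(G_{yi}-ha_yG_{xi})-hG_{xy}G_{yi}+O_1(h^2\Psi^2).
\end{gather*}
Also $G^+_{yi}=O_2(\Gamma)$ and $f=1+O(h)$. Multiplying these expansions, we find
\[
h^{-1}\ell_i^+f^+_{xi}G^+_{yi}=\ell_if(a_xJ_{xy},a_i)J_{xy}\bigl(h^{-1}G_{yi}-a_yG_{xi}\bigr)-\ell_iG_{xy}G_{yi}+O_1(h\Psi^2).
\]
We average over all $x,y,i$, using \eqref{inadm}. By \eqref{G1}, the average of $\ell_iG_{xy}G_{yi}$ is at most $N^{-2}\|G\one\|\|G\ell\|\lesssim h\Gamma^2$. In the term containing $h^{-1}G_{yi}$ we exchange $x$ and $y$. By the definitions of $\cT$ and $f$,
\[
h^{-1}\av{\ell_i^+f^+_{xi}G^+_{yi}}-z\av{\ell_if_{xi}G_{xi}}=\bigl\langle\ell_iG_{xi}\,(\cT f(\cdot,a_i))(a_x)\bigr\rangle+o(\Psi^2)=\mathcal I+o(\Psi^2).
\]

It remains to bound the contribution of $Y^+-Y$ to \eqref{second}. For each admissible pair, $\ell_i^+f^+_{xi}+1/\xi$ has $L^2$ norm $O(h)$ in $i$. Moreover $G^+_{yi}-G_{yi}=O_2(h\Gamma)$. So Cauchy--Schwarz in $i$ and \eqref{G1} give
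\[
\frac1N\sum_i\ell_i^+f^+_{xi}G^+_{yi}=-\frac{(G\one)_y}{N\xi}+O_2(h\Gamma)=O_2(h\Gamma).
\]
Therefore $|\EO[\mathcal IY]|\le o(1)\EO[\Psi^2|Y|]+C\,\EO[\Gamma\|Y^+-Y\|]$. This is covered by the error in \eqref{ibp}. \qed

\section{Local limit theorem: Proof of Proposition \ref{prop:llt}}\label{sec:llt}

\subsection{The first correction in $1/d$}
By Lemma \ref{lem:dec}(iii), with high probability
\[
\av\alpha=1+o(h^2),\qquad\av{(\alpha-1)^2}=h^2+o(h^2),\qquad\av{(\alpha-1)^4}\lesssim h^4 .
\]
Let $\mu:=\av g$. Then $\Sigma(g)=\mu(\alpha-1)+O_2(h^2)$, and hence $\|\Sigma(g)^2\|\lesssim h^2$. Expanding $g=-1/(\xi+\Sigma(g))$ gives $\mu=-1/\xi+O(h^2)$ and
\begin{equation}\label{gexp}
g=\mu+\mu^3(\alpha-1)+O_2(h^2).
\end{equation}
Consequently
\[
\av{g\,Sg}=\mu^2\av\alpha+2\mu\av{(\alpha-1)(g-\mu)}+O(h^3)=\mu^2+2h^2\mu^4+o(h^2).
\]
The average of the tree equation reads $1+\zeta\mu+\av{g\,Sg}-h^2\mu^4=O(h^3)$. So $\zeta=-\mu^{-1}-\mu-h^2\mu^3+o(h^2)$ uniformly on $\mathbb U$. At the critical point this gives
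\begin{equation}\label{Lmu}
\mu(\xi_*)=-1+\tfrac32h^2+o(h^2),\qquad L=2+h^2+o(h^2).
\end{equation}
In the rest of this section $g$ and $\mu$ are evaluated at $\xi_*$, and
\[
\chi(t):=\av{\ee^{\ii tg}}.
\]

\subsection{A recursion for $\chi$}
Let $\Theta(t):=-\bar t/\max(|t|,\epsilon/4)^2$. This is a bounded Lipschitz function, equal to $-1/t$ for $|t|\ge\epsilon/4$. Given the core, let $l$ be $\Poi(d)$, let $y_1,y_2,\dots$ be independent uniform vertices, and put $X:=L+h^2\sum_{i\le l}g_{y_i}$.

\begin{lemma}\label{lem:rde}
With high probability, $\chi(t)=\mathbf E\,\ee^{\ii t\Theta(X)}+o(1)$ uniformly for $|t|\le N^{2/5}$.
\end{lemma}

\begin{proof}
Let $U$ be a deterministic set of $\lceil d^2\rceil$ vertices. By exchangeability, we may regard $U$ as a uniform sample. As $|U|\gg\log N$, Hoeffding's inequality and a union bound over a grid of $t$ show that, with high probability,
\[
\chi(t)=|U|^{-1}\sum_{x\in U}\ee^{\ii tg_x}+o(1)\qquad\text{for all }|t|\le N .
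\]
Now condition on $A^U$. Up to $o(1)$ in total variation, the vertices of $U$ are joined to independent $\Poi(d)$ numbers of independent uniform vertices. Choose $r$ with $d^r=N^{0.45+o(1)}$. By Lemma \ref{lem:apriori}(a), with high probability all these neighbours are more than $r$ apart in $A^U$, and their $r$-balls are trees. Lemma \ref{lem:loc} and \eqref{cavity} then give, for all $x\in U$,
\[
g_x=\Theta\Bigl(L^U+h^2\sum_{y\sim x}g_y^U(\xi_*^U)\Bigr)+O(N^{-0.44}).
\]
The main terms are conditionally independent and identically distributed. We apply Hoeffding's inequality once more. Finally, by Lemma \ref{lem:loc}(i), replacing $L^U$ and $g^U(\xi_*^U)$ by $L$ and $g$ changes the expectation by at most $|t|N^{-1+o(1)}$.
\end{proof}

\begin{lemma}\label{lem:chi}
There is a constant $c>0$ such that, with high probability,
\[
|\chi(t)|\le\exp\bigl(-c\min(t^2/d,1)\bigr)\quad\text{for }|t|\le d^4,\qquad|\chi(t)|\le\ee^{-4}\quad\text{for }d^3/2\le|t|\le N^{2/5}.
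\]
\end{lemma}

\begin{proof}
By \eqref{gexp}, the empirical law of $\sqrt d(g-\mu)$ converges to the standard Gaussian law, together with its second moment. This gives the claim for $|t|\le\sqrt d$. Next, \eqref{gexp} and the Poisson approximation of the degrees give
\[
|\chi(t)|\le\exp\bigl(-d(1-\cos(\mu^3t/d))\bigr)+C|t|/d+o(1).
\]
This gives the claim for $|t|\le c_1d$, with a small constant $c_1$.

Let $c_1d\le|t|\le d^{7/4}$. In Lemma \ref{lem:rde} we condition on $l$, and we may assume $l=(1+o(1))d$. Then $X$ has conditional mean $X_l=1+o(1)$ and variance $O(d^{-2})$. Linearizing $\Theta$ at $X_l$ costs $O(|t|d^{-2})=o(1)$. Hence
\[
|\chi(t)|\le\max_l\bigl|\chi\bigl(t/(dX_l^2)\bigr)\bigr|^l+o(1).
\]
The argument on the right has modulus in $[c_1/2,2d^{3/4}]$. By the previous bounds, $|\chi(t)|$ is therefore bounded away from $1$.

Finally, let $|t|\ge d^{7/4}$. Take a smooth cutoff $\vartheta$ supported in $[0.9,1.1]$ and equal to $1$ near $1$. Since $X\to1$ in probability, $\chi(t)=\mathbf E[1_{l\ge d/2}\,\vartheta(X)\ee^{-\ii t/X}]+o(1)$. The Fourier transform of $\vartheta(x)\ee^{-\ii t/x}$ is bounded. By two integrations by parts, it is $O((|s|+|t|)^{-2})$ at frequencies $s$ with $s/t\notin[\frac12,2]$. Given $l$, the characteristic function of $X$ has modulus $|\chi(s/d)|^l$. Fourier inversion thus gives, uniformly in $t$,
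\[
|\chi(t)|\le o(1)+C|t|\max_{1/2\le s/t\le2}|\chi(s/d)|^{d/2}.
\]
The frequencies $s/d$ have modulus in $[\sqrt d,|t|/2]$, so we can argue by induction over dyadic ranges of $|t|$. For $|t|\le d^4$, the last term is at most $Cd^4\ee^{-cd/2}=o(1)$. For $|t|\ge d^4$, it is at most $CN^{2/5}\ee^{-2d}=o(1)$. In both cases $|\chi(t)|=o(1)$, which closes the induction.
\end{proof}

\subsection{Conclusion of the proof}
Let $\mathsf S_l:=\sum_{i\le l}(g_{y_i}-\mu)$ for deterministic $l\in[d/2,3d]$. For fixed $t$, the characteristic function of $\mathsf S_l$ is $\ee^{-lt^2/(2d)}+o(1)$. By Lemma \ref{lem:chi}, the difference of the two also tends to zero in $L^1([-N^{2/5},N^{2/5}])$.

The indicator of an interval has a majorant and a minorant whose Fourier transforms are supported in this range, at $L^1$ distance $O(N^{-2/5})$ (the Beurling--Selberg functions). Hence, uniformly over intervals with $|I|\ge\theta$,
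\begin{equation}\label{llt}
\mathbf P(\mathsf S_l\in I)=\int_I\frac{\ee^{-ds^2/(2l)}}{\sqrt{2\pi l/d}}\,\mathrm ds+o(|I|).
\end{equation}
With $l=d_x-2$, this proves (i).

For (ii) we also need a tail bound. The summands are bounded and have variance $O(1/d)$, so $\mathbf E\,\ee^{\pm2\mathsf S_l}\lesssim1$. Let $l\ge\Delta$, and split $\mathsf S_l$ into two halves. If $\mathsf S_l\in I$, one half has modulus at least $\dist(0,I)/2$. Applying \eqref{llt} to the other half gives
\begin{equation}\label{tail}
\mathbf P(\mathsf S_l\in I)\lesssim|I|\,\ee^{-\dist(0,I)}.
\end{equation}

Given $d_x=l$, the variable $dV_x^*$ has the law of $dL+l\mu+\mathsf S_l$. By \eqref{Lmu}, $dL+l\mu=2d-l+O(1)$, and it equals $2d+4-l+o(1)$ when $l=2d+O(1)$. By Lemma \ref{lem:dec}(i),
\[
n\,\mathbf P(d_x=l)=(1+o(1))N\ee^{-d}d^l/l!\,.
\]
These weights are at most $C2^{|l-2d|}$ times their value at $l=\lfloor2d\rfloor$. So \eqref{tail} allows us to sum \eqref{llt} over $l$ by dominated convergence. For a fixed bounded interval $I$, we get
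\[
n\,\mathbf P(\sigma V_x^*/2\in I)=(1+o(1))\frac{2d|I|}\sigma\sum_lN\ee^{-d}\frac{d^l}{l!}\,\frac{\ee^{-(l-2d-4)^2/4}}{\sqrt{4\pi}}\longrightarrow|I|,
\]
by \eqref{Lsigma}. Under $\mathbf P$ the $V_x^*$ are independent and identically distributed, so (ii) follows. \qed

\appendix
\section{Additional technical results and proofs}\label{app}

\subsection{Decoupling: Proof of Lemma \ref{lem:dec}}
Chernoff's bound gives $\P(\mathrm{Bin}(N,p)\ge(2-2\epsilon)d)\le N^{\gamma+\tau-1}$. First and second moment computations then show the following with high probability: (i) holds, no two hubs are adjacent, all degrees are at most $3d$, and the empirical degree distribution of $\mathbb G$ is within $N^{-1/3}$ of $\Poi(d)$. Deleting the hubs changes at most $3dn$ degrees.

Let $\P_0$ be the law of the core described in (ii). Under $\P_0$, each edge is present with probability at most $p$, whatever the state of the other edges. So $\P_0$ is dominated by the product measure. For fixed $j$, any $j$ given vertices therefore all have degree $\Delta$ with probability at most $N^{(\gamma+\tau-1)j}$. By factorial moments, with very high probability
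\begin{equation}\label{sat}
\text{at most $N^{\gamma+2\tau}$ vertices of the core have degree $\Delta$.}
\end{equation}

Condition $\mathbb G$ on its set of hubs and on the absence of edges between them. The resulting law has the following description. Sample the core from $\P_0$. Independently, sample each hub row as a Bernoulli vector conditioned on having more than $\Delta$ ones. Then condition on no core vertex having total degree above $\Delta$.

Given any core satisfying \eqref{sat}, the last event has probability $1-o(1)$, since $\gamma+2\tau<1/2$. So the last conditioning costs $o(1)$ in total variation. Replacing the hub rows by those in (ii) costs $O(nd^2/N)=o(1)$. This proves (ii) and the claim on the degrees in (iii).

The same description shows that the conditional law of the core has density at least $1/2$ with respect to $\P_0$ on \eqref{sat}. We may discard the values of $n$ for which the event of having $n$ mutually nonadjacent hubs has probability below $N^{-2}$. The core is a principal submatrix, so \eqref{gapfull} transfers to $\P_0$. \qed

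\subsection{A priori estimates: Proof of Lemma \ref{lem:apriori}}
We use the following bound. Let $0\le f_y\lesssim1$ depend only on the edges not incident to $x$, and suppose $\av f=o(1)$ at a deterministic rate. Let $t\to\infty$ so slowly that $\av{\ee^{tf}-1}\le1$. Then
\begin{equation}\label{bennett}
\P\bigl((Sf)_x\ge t^{-1/2}\bigr)\le\ee^{-d(\sqrt t-1)},
\end{equation}
by the exponential Markov inequality. So $(Sf)_x=o(1)$ with very high probability. The same argument applies to a sum of $f$ over at most $3d$ independent uniform vertices.

\medskip\noindent\emph{Part (a).}
Only the claim about trees remains. Fix $j$ vertices and explore their $r$-balls by a simultaneous breadth-first search. It discovers at most $j(2d)^{r+1}$ vertices. If each ball contains a cycle, the search finds at least $j$ edges between vertices that were already discovered. This has probability at most $(j^2(2d)^{2r+2}p)^j=(N^{o(1)}d^{2r}/N)^j$. Factorial moments give the claim. Passing from $A$ to $A^U$ preserves (a), since $S^U$ is a compression of $S$.

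\medskip\noindent\emph{Part (b).}
Recall $\Sigma$ from \eqref{Sigma} and $\Theta$ from Section \ref{sec:llt}. When $\|S-\Pi\|_\op\lesssim h$, the map $f\mapsto\Theta(\xi+\Sigma(f))$ is an $O(h)$-contraction in $\ell^2$ on the set $|f|_\infty\le4/\epsilon$. Let $g$ be its fixed point. Since $\|\Sigma(g)\|\lesssim h$, we have $\|g+1/\xi\|\lesssim h$.

Let $g^{\{x\}}$ be the fixed point for $A^{\{x\}}$. The two maps differ by $O(1)$ in $\ell^2$, so $|g-g^{\{x\}}|_2\lesssim1$. By Cauchy--Schwarz, $(Sg)_x=(Sg^{\{x\}})_x+O(h)$. Applying \eqref{bennett} to $|g^{\{x\}}+1/\xi|$, we get with very high probability
\[
\xi+\Sigma_x(g)=\xi-(\alpha_x-1)/\xi+o(1).
\]
A grid argument makes this uniform in $\xi$. Since $\alpha_x\le2-\epsilon+o(1)$ and $\delta$ is small, the right-hand side has modulus at least $\epsilon/2$. So the truncation in $\Theta$ is inactive, $g$ solves the tree equation, and \eqref{g} holds. Holomorphy follows from the implicit function theorem, and reality from uniqueness. The same proof applies to $A^U$.

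\medskip\noindent\emph{Part (c).}
This is a version of \cite[Theorem 3.1]{ADK3} for the conditioned graph, and we use the same bootstrap. Fix $z$ and a large constant $C_0$, and suppose that
\begin{equation}\label{boot}
\max_{x,y}|G_{xy}|+\max_x|a_x|^{-1}\le C_0 .
\end{equation}
Then $G^{(x)}$ has bounded entries, by \eqref{minor}. Call $y$ and $i$ \emph{partners} if $|G^{(x)}_{yi}|\ge d^{-2}$. By the Ward identity, each vertex has at most $N^{1-\tau/2}$ partners.

By a union bound over the row $x$, the following hold with very high probability. No vertex has more than $d^{1/4}$ partners among the neighbours of $x$. These neighbours contain at most $d^{1/4}$ disjoint pairs of partners. Hence they contain $O(\sqrt d)$ pairs of distinct partners in total. By \eqref{minor} and Schur's formula, it follows that
\[
\max_{y\ne x}|G_{xy}|\lesssim d^{-1/4},\qquad-1/a_x=z+(Sa)_x+o(1).
\]
Since $\|Sa-m\|\lesssim h$, we obtain $\|1+(z+m)a\|=o(1)$. Hence $1+zm+m^2=o(1)$ and $\|a-m\|=o(1)$. Now apply \eqref{bennett} to $|G^{(x)}_{yy}-N^{-1}\tr G^{(x)}|$. It gives
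\[
-1/a_x=z+\alpha_xm+o(1)\qquad\text{for all }x.
\]
We decrease $\eta$ along a fine grid, starting from $\eta=2$, where \eqref{boot} holds. At each step $m$ is within $o(1)$ of one of the roots $m_{\rm sc}$ and $1/m_{\rm sc}$. Initially it is the first, and the distance between the roots decreases as $\eta$ decreases. So $m=m_{\rm sc}+o(1)$ throughout. Since $\epsilon/2\le|z+\alpha_xm_{\rm sc}|\le R+5$, we recover \eqref{boot} with $C_0/2$, and the bootstrap continues. \qed

\subsection{The universal cover: Proof of Lemma \ref{lem:cover}}
Let $\widehat H$ be $h$ times the adjacency operator of the universal cover, so that $L=\|\widehat H\|_\op$. Root a component of the cover. Define $f=1$ at the root, and $f_y=-hg_{y\to x}(\xi_*)f_x$ if $x$ is the parent of $y$. Then $f>0$, and \eqref{cavity} gives $\widehat Hf\le\zeta(\xi_*)f$. By Schur's test, $L\le\zeta(\xi_*)$.

For the converse, note that at $\xi=1+\delta/2$ the derivatives of $\zeta$ and of all $g_{x\to y}$ are positive, by \eqref{g}. So these functions have positive imaginary parts for $\xi$ slightly above this point. For such $\xi$, \eqref{cavity} shows that $g_x$ is the Green function at the root of the cover truncated at any depth, with a bounded dissipative potential on the boundary. These resolvents have norm at most $1/\im\zeta$, and they converge strongly as the depth grows. Hence $\av{g(\xi)}=\widehat m(\zeta(\xi))$, where $\widehat m$ is the average diagonal Green function of $\widehat H$.

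If $L<\zeta(\xi_*)$, this identity continues analytically along the real axis to $\xi_*$. It then gives $\av g'(\xi_*)=0$. But $\av g'(\xi_*)=1-\zeta'(\xi_*)=1$, a contradiction. \qed

\end{document}
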